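\documentclass[review]{elsarticle}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Condition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\D{\mathscr{D}}\def\F{\mathscr{F}}
\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}

\begin{document}
\begin{frontmatter}
\title{Well-posedness of the martingale problem for super-Brownian motion
with singular or discontinuous density-dependent branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional super-Brownian motion whose branching rate is a
function of the position and the local density. The martingale problem is
shown to be well posed for a class of rates which may jump, vanish on
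intervals, or blow up at zero density. In particular, nonnegative solutions of
$\partial_tu=\frac12\Delta u+u^p\dot W$ are unique in law in the whole range
$0<p\le1$. The proof compares two solutions in the directionally convex order
after moving one of them by a small adapted field.
\end{abstract}
\end{frontmatter}

\section{Introduction and main results}

Write $M(\R)$ for the space of finite measures on $\R$ with the weak topology,
and $\<\nu,\phi\>$ for the integral of $\phi$ against a measure or a density
$\nu$. Given a branching rate $\gamma:\R\times(0,\infty)\to[0,\infty)$, put
\begin{equation}\label{agamma}
a(x,r)=r\gamma(x,r)\quad(r>0),\qquad a(x,r)=0\quad(r\le0).
\end{equation}
A continuous adapted $M(\R)$-valued process $(X_t)_{t\ge0}$ solves the
martingale problem (MP) if it has a predictable density $\mu_t(x)$ at almost
every time and, for each $\phi\in C_b^2(\R)$,
\begin{equation}\label{mp1}
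M_t(\phi)=\<X_t,\phi\>-\<X_0,\phi\>-\frac12\int_0^t\<X_s,\phi''\>ds
\end{equation}
is a continuous martingale with
\begin{equation}\label{mp2}
\<M(\phi)\>_t=\int_0^t\int_\R a(x,\mu_s(x))\phi(x)^2\,dx\,ds .
\end{equation}
The initial density $\mu_0$ is taken nonnegative, bounded, continuous and
integrable. The corresponding stochastic partial differential equation (SPDE) is
\begin{equation}\label{spde}
\partial_tu_t(x)=\tfrac12\Delta u_t(x)+\sqrt{a(x,u_t(x))}\,\dot W(t,x),
\end{equation}
where $W$ is a space-time white noise. For constant $\gamma$ the solution is
super-Brownian motion, and uniqueness follows from the log-Laplace equation;
see Watanabe \cite{W68} and Konno and Shiga \cite{KS88}.

Duality also applies to $a(x,r)=r^{2p}$ with $1/2<p<1$, as shown by Mytnik
\cite{M98}. For $0<p<1/2$ nonnegative solutions exist (Mueller and Perkins
\cite{MP92}), but to our knowledge their uniqueness in law has remained open.
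Pathwise uniqueness holds when $\sqrt a$ is H\"older continuous of order at
least $3/4$ (Mytnik and Perkins \cite{MP11}; Li, Xiong and Yang \cite{LXYb}),
and it fails for super-Brownian motion itself (Li and Sun \cite{LS26}). On the
torus, Han \cite{H26} proved weak uniqueness for nondegenerate coefficients of
any positive H\"older order.

Ji, Xiong and Yang \cite{JXY} posed the problem of well-posedness for a rate
$\gamma(\mu_s(x))$. They studied a nonlocal substitute, in which the rate is
constant in space on each interval of a finite partition. The best result on
the local problem is due to Li, Xiong and Yang \cite{LXYa}: the MP is well posed
if $\gamma$ is bounded, continuous and strictly positive on $\R\times[0,\infty)$,
and locally Lipschitz in $x$. Here we relax each of these four assumptions.

For $\eps\ge0$, call $q:\R\to[0,\infty)$ \emph{$\eps$-increasing} on an interval
if $q(r)\le(1+\eps)q(r')$ for all $r\le r'$ in it, and \emph{$\eps$-decreasing}
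if this holds for all $r\ge r'$ in it. We call $q$ \emph{locally almost monotone}
if, for every $\eps>0$, each point has a neighbourhood on which $q$ is
$\eps$-increasing or $\eps$-decreasing. If $\eps=0$ may be taken, $q$ is
\emph{locally monotone}. A locally almost monotone function has one-sided
limits, hence at most countably many discontinuities. The following conditions
concern a general function $a$ on $\R^2$, not necessarily of the form
\eqref{agamma}.

\begin{con}\label{c1}
We have $a(x,r)=G(x,r)q(r)\le K^2(1+r^2)$ for a constant $K$, where
\begin{itemize}
\item[(i)] $G$ is Borel and, on each bounded subset of $\R^2$, it lies between
two positive constants and is uniformly continuous in $r$, uniformly in $x$;
\item[(ii)] $q$ is locally almost monotone, and $q(r)=0$ whenever
$\liminf_{r'\to r}q(r')=0$.
\end{itemize}
\end{con}

\begin{con}\label{c2}
One of the following holds, with Lipschitz constants that are uniform on
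bounded subsets of $\R^2$.
\begin{itemize}
\item[(a)] There is a finite set $S\subset\R$ such that $G$ is Lipschitz in $x$
on each component of $\R\setminus S$.
\item[(b)] $G$ is Lipschitz in $r$, and $q$ is locally monotone.
\end{itemize}
\end{con}

Let $J(x)=1/\cosh x$. A \emph{weak solution} of \eqref{spde} is a jointly
continuous adapted real field $u$ such that
$\int_0^T\<u_t^2,J\>dt<\infty$ almost surely for all $T$ and, with
$\beta_s(y)=\sqrt{a(y,u_s(y))}$,
\begin{equation}\label{weak}
\<u_t,\phi\>=\<u_0,\phi\>+\frac12\int_0^t\<u_s,\phi''\>ds
+\int_0^t\int_\R\phi(y)\beta_s(y)W(ds,dy),\quad \phi\in C_c^\infty(\R).
\end{equation}

\begin{thm}\label{t1}
Under Condition \ref{c1}, \eqref{spde} has a weak solution for every
$u_0\in C_b(\R)$. If $a$ is of the form \eqref{agamma}, the solution can be
taken nonnegative when $u_0\ge0$, the MP (\ref{mp1}, \ref{mp2}) has a solution,
and every solution of the MP has a density which is a weak solution of
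\eqref{spde}.
\end{thm}

\begin{thm}\label{main}
Under Conditions \ref{c1} and \ref{c2}, the weak solution of \eqref{spde} is
unique in law for every $u_0\in C_b(\R)$. In particular, if $a$ is of the form
\eqref{agamma}, the MP (\ref{mp1}, \ref{mp2}) is well posed.
\end{thm}

\begin{thm}\label{t3}
Under Condition \ref{c1} alone, there is a countable set $\mathcal N$ such that
the conclusions of Theorem \ref{main} hold for $\kappa a$ whenever
$\kappa\in(0,\infty)\setminus\mathcal N$.
\end{thm}

Taking $G=k^2$ and $q(r)=r^{2p}1_{\{r>0\}}$, for which (b) holds, we obtain the
whole range of power laws.

\begin{cor}\label{cor}
Let $0\le p\le1$, and let $k>0$ be Borel, bounded, and locally bounded away from
zero. For every nonnegative $u_0\in C_b(\R)$, the equation
$\partial_tu=\frac12\Delta u+k(x)u^p1_{\{u>0\}}\dot W$ has a nonnegative weak
solution, and it is unique in law.
\end{cor}

\begin{rem}\rm
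(1) The well-posedness theorem of \cite{LXYa} is the case $q(r)=r^+$ of (a),
with $S$ empty and $G$ bounded. Theorem \ref{main} also covers:
\begin{itemize}
\item $\gamma(r)=r^\alpha g(r)$ with $-1\le\alpha\le1$ and $g$ bounded and
c\`adl\`ag on $[0,\infty)$, provided $g$ and its left limits are positive;
\item $a(r)=((r(1-r))^+)^{p}$ for every $p>0$;
\item signed solutions with any continuous $a(r)>0$ of at most quadratic
growth, which removes, on the line, the H\"older hypothesis of \cite{H26}.
\end{itemize}
The nonlocal rates of \cite{JXY} are of a different type and are not included.

(2) Local almost monotonicity cannot be dropped from Theorem \ref{main}. For
$q(r)=|r|^{2p}$ with $0<p<3/4$ it fails at the single point $0$, and Mueller,
Mytnik and Perkins \cite{MMP} constructed a nonzero solution starting from zero.

(3) We do not know whether $\mathcal N$ can be nonempty. We have also not been
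able to treat an arbitrary Borel rate $\gamma(r)$ lying between two positive
constants.
\end{rem}

Our proof uses the comparison principle of Cox, Fleischmann and Greven
\cite{CFG} for interacting diffusions, which was transferred to SPDEs in
\cite{JKM,CK}. From \cite{LXYa} we take the plan of squeezing a solution between
regular equations, closing the gap by a parabolic dilation, and localizing in
space through short-time second moments. That plan needs a regular coefficient
between $a$ and $\kappa a$ for $\kappa$ close to $1$. None exists at a jump, or
at a zero such as that of $r^{2p}$ with $p<1/2$. The new step is to move the
solution by a small adapted field, in the direction in which $q$ decreases
(Proposition \ref{shift}). This creates a drift, whose effect is bounded
independently of the Lipschitz constant of the comparison equation
(Proposition \ref{err}). The same device replaces the dilation in case (b).

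We write $P_t$ and $p_t$ for the semigroup and kernel of $\Delta/2$, and
$\|u\|_J=\<|u|,J\>$. Note that $J\le1$ and $|J''|\le J$. Spaces of continuous
functions carry the locally uniform topology. The map $\pi_I$ is the nearest
point projection onto a closed interval $I$, and $\pi_A=\pi_{[-A,A]}$. We fix an
even $\chi\in C_c^\infty((-2,2))$, nonincreasing on $[0,\infty)$ and equal to $1$
on $[-1,1]$, and put $\chi_R=\chi(\cdot/R)$. Relations between predictable
fields are understood $\P\otimes ds\otimes dy$-almost everywhere. The constant
$C$ may vary between occurrences.

Section 2 proves Theorem \ref{t1}, and Section 3 proves Theorems \ref{main} and
\ref{t3}. Section 4 contains three lemmas based on lattice approximation, which
do not rely on the results of Sections 2 and 3.

\section{Proof of Theorem \ref{t1}}

An \emph{initial field} is an $\F_0$-measurable random continuous function
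$u_0$ with $\sup_x\E|u_0(x)|^p<\infty$ for all $p$. A jointly continuous adapted
field $u$ is an \emph{It\^o field} with noise coefficient $\beta$ and drift $f$
if $\beta,f$ are predictable, each moment of $u,\beta,f$ is bounded on every
strip $[0,T]\times\R$, and
\begin{equation}\label{mild}
u_t(x)=P_tu_0(x)+\int_0^tP_{t-s}f_s(x)ds
+\int_0^t\int_\R p_{t-s}(x-y)\beta_s(y)W(ds,dy).
\end{equation}
The drift is zero unless it is mentioned, and then \eqref{mild} is equivalent
to \eqref{weak}. We use the following standard facts; see \cite{W86,S94} for the
first two and \cite{EM90} for the third.
\begin{itemize}
\item[(F1)] Let $\varsigma(s,y,r)$ be predictable and Lipschitz in $r$ with a
deterministic constant, and let $\varsigma(s,y,0)$ have bounded moments on
strips. For each initial field there is a unique It\^o field with
$\beta_s(y)=\varsigma(s,y,u_s(y))$. If $\varsigma$ is deterministic, the law of
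$u$ depends only on that of $u_0$.
\item[(F2)] If $|\beta|\le K(1+|u|)$, the moments of $u$ on $[0,T]\times\R$ are
bounded in terms of $K$, $T$ and the moments of $u_0$. With constants of the
same kind, the increments of the stochastic integral in \eqref{mild} have $L^p$
norm at most $C(|t-t'|^{1/4}+|x-x'|^{1/2})$.
\item[(F3)] Continuous martingales $M(\phi)$, linear in $\phi$, with quadratic
variations $\int_0^t\<\beta_s^2,\phi^2\>ds$ can be written as
$\int_0^t\int\phi\beta\,dW$ on an extension of the probability space.
\end{itemize}
A Borel function $\sigma(x,r)$ is \emph{regular} if it is Lipschitz in $r$
uniformly in $x$ and $0\le\sigma\le K(1+|r|)$. The field given by (F1) with
$\varsigma=\sigma$ is called the \emph{$\sigma$-solution}.

Let $q_*\le q\le q^*$ be the lower and upper semicontinuous envelopes of $q$,
and put $a_*=Gq_*$, $a^*=Gq^*$. A \emph{relaxed solution} is an It\^o field with
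\[
a_*(y,u_s(y))\le\beta_s(y)^2\le a^*(y,u_s(y)).
\]
For $n\ge K$ define
\[
\sigma_n^+(x,r)=\sup_{r'}\big\{\sqrt{a(x,r')}-n|r-r'|\big\},\qquad
\sigma_n^-(x,r)=\inf_{r'}\big\{\sqrt{a(x,r')}+n|r-r'|\big\}.
\]
These functions are regular, $\sigma_n^+\downarrow\sqrt{a^*}$ and
$\sigma_n^-\uparrow\sqrt{a_*}$. If $a$ is bounded, then
\begin{equation}\label{near}
\sigma_n^+(x,r)^2\le\sup\big\{a(x,r'):|r'-r|\le\|a\|_\infty^{1/2}/n\big\}.
\end{equation}

\begin{lemma}\label{reg}
Let $u_0\in C_b(\R)$. Let $u,\beta$ be predictable, with $|\beta|\le K(1+|u|)$
and $\int_0^T\<|u_s|+\beta_s^2,J\>ds<\infty$ almost surely for all $T$. If
\eqref{weak} holds for almost every $(\omega,t)$, then $u$ agrees almost
everywhere with an It\^o field with noise coefficient $\beta$.
\end{lemma}

\begin{proof}
Testing against $P_{t-s}\phi$ and using the stochastic Fubini theorem gives
\eqref{mild} for almost every $(\omega,t,x)$. Let $v$ be given by (F1) with
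$v_0=u_0$ and $\varsigma=\beta(1+|r|)/(1+|u|)$. Its noise coefficient $\beta'$
satisfies $|\beta-\beta'|\le K|u-v|$. Let $\tau_m$ be the first time that
$\int_0^t\<\beta_s^2,J\>ds=m$, and put
$D(t)=\E[\<(u_t-v_t)^2,J\>;t\le\tau_m]$. For $s\le T$ we have
$\int p_s(x-y)^2J(x)dx\le Cs^{-1/2}J(y)$. Hence, for almost every $t\le T$,
\[
D(t)\le C\int_0^t(t-s)^{-1/2}\E\big[\<(\beta_s-\beta_s')^2,J\>;s\le\tau_m\big]ds .
\]
The right side is integrable in $t$ and is at most
$C\int_0^t(t-s)^{-1/2}D(s)ds$. So $D=0$ almost everywhere, and we let
$m\to\infty$.
\end{proof}

\begin{lemma}\label{tight}
Let $\sigma_n$ be $\sigma_n^+$ or $\sigma_n^-$, and let $u^n$ be
$\sigma_n$-solutions. Suppose that their initial fields are tight in $C(\R)$ and
have moments bounded uniformly in $n$ and $x$. Then $(u^n)$ is tight in
$C(\R_+\times\R)$, and each limit point is the law of a relaxed solution.
\end{lemma}

\begin{proof}
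Tightness follows from (F2) and Kolmogorov's criterion. The random measures
$A^n=\sigma_n(y,u^n_s(y))^2dy\,ds$ are tight in the vague topology. Passing to a
subsequence and using Skorokhod's representation, assume that
$(u^n,A^n)\to(u,A)$ almost surely. For $n\ge m$ we have
$\sigma_m^-\le\sigma_n\le\sigma_m^+$, and $\sigma_m^\pm$ are continuous in $r$.
Therefore
\[
\sigma_m^-(y,u_s(y))^2dy\,ds\le A\le\sigma_m^+(y,u_s(y))^2dy\,ds .
\]
Letting $m\to\infty$ gives $A=\beta^2dy\,ds$ with
$a_*(y,u)\le\beta^2\le a^*(y,u)$. Differentiating backwards in time, we choose
$\beta$ predictable for the filtration of $(u,A)$. By the uniform moment bounds,
$\<u_t,\phi\>-\<u_0,\phi\>-\frac12\int_0^t\<u_s,\phi''\>ds$ is a martingale in
this filtration, with quadratic variation $\int_0^t\<\beta_s^2,\phi^2\>ds$.
Now apply (F3).
\end{proof}

\begin{lemma}\label{level}
For an It\^o field $u$ and $r_0\in\R$, we have $\beta=0$ almost everywhere on
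$\{u=r_0\}$.
\end{lemma}

\begin{proof}
Put $H_t(x)=1_{\{u_t(x)=r_0\}}$ and $Z=h^{-1/4}(u_{t+h}(x)-P_hu_t(x))$. Then
$\E[Z|\F_t]=0$ and $\E Z^4\le C$. The variable
$Z'=\pi_M(h^{-1/4}(r_0-P_hu_t(x)))$ is $\F_t$-measurable, and it equals
$\pi_M(Z)$ when $H_{t+h}(x)=1$. Hence
\[
\E[H_t(x)Z^2]=\E[H_t(x)Z(Z-Z')]
\le CM^{-2}+C_M\big(\E|H_{t+h}(x)-H_t(x)|\big)^{1/2}.
\]
By the It\^o isometry, the left side equals
\[
h^{-1/2}\int_0^h\int_\R p_{h-s}(x-y)^2\,\E[H_t(x)\beta_{t+s}(y)^2]\,dy\,ds .
\]
Translations are continuous in $L^1$. So, as $h\to0$, this expression tends to
$\pi^{-1/2}\E[H_t(x)\beta_t(x)^2]$ in $L^1_{\rm loc}(dt\,dx)$, while
$\E|H_{t+h}(x)-H_t(x)|$ tends to $0$ in the same space. Let $M\to\infty$.
\end{proof}

\noindent{\it Proof of Theorem \ref{t1}.}
Let $u$ be a limit point of the $\sigma_n^-$-solutions $u^n$ started at $u_0$.
It is a relaxed solution, so $\beta^2=a(y,u)$ wherever $q$ is continuous at $u$.
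Let $r_0$ be one of the countably many discontinuities. If $q_*(r_0)>0$, Lemma
\ref{level} shows that $\{u=r_0\}$ is a null set. If $q_*(r_0)=0$, then
$q(r_0)=0$ and $\beta=0$ on that set. Thus $u$ is a weak solution, after the sign
of $\beta$ is absorbed into $W$.

Suppose now that \eqref{agamma} holds and $u_0\ge0$. Then $\sigma_n^-(x,0)=0$.
Apply Lemma \ref{kato} to $u^n$ and the zero field, and subtract the heat
equation for $\E u^n$. The nonnegative function $g=\E|u^n|-\E u^n$ then satisfies
$\<g_t,J\>\le\frac12\int_0^t\<g_s,J\>ds$. So $u^n\ge0$, and hence $u\ge0$.

Take $u_0=\mu_0$ and $X_t(dx)=u_t(x)dx$, so that
$\E\<X_t,1\>=\<\mu_0,1\>$. For $\phi\in C_b^2(\R)$, the variables
$M_T(\phi\chi_R)$ converge in $L^1$ as $R\to\infty$. By Doob's inequality, the
martingales $M(\phi\chi_R)$ converge uniformly on $[0,T]$ in probability to a
continuous martingale, and their quadratic variations converge as well. The case
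$\phi=1$ shows that $\<X_t,1\>$ is finite and continuous, so $X$ is continuous
in $M(\R)$. The limit is then $M(\phi)$, and monotone convergence gives
\eqref{mp2}.

Conversely, let $X$ solve the MP. By (F3) its density satisfies \eqref{weak} for
almost every $t$, and $\int_0^T\<\beta_s^2,1\>ds=\<M(1)\>_T<\infty$. Lemma
\ref{reg} gives a continuous version of the density. By continuity, it is a
density of $X_t$ for all $t$. \qed

\section{Proofs of Theorems \ref{main} and \ref{t3}}

By Lemma \ref{reg}, every weak solution is a relaxed solution. We prove
uniqueness in this larger class.

Let $\D$ consist of the functionals
$F(u)=\Phi(\<u,\phi_1\>,\dots,\<u,\phi_k\>)$, where the $\phi_i$ are nonnegative
bounded Borel functions with compact support, $\Phi$ is smooth with bounded
derivatives of each order at least two, and
\[
\partial_i\partial_j\Phi\ge0\qquad\text{for all }i,j .
\]
Such a $\Phi$ is called directionally convex. Let $\D_1$ be the subclass for
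which $\nabla\Phi$ is also bounded. Its members are Lipschitz for $\|\cdot\|_J$.
Given $\Psi\in C_c^\infty(\R^k)$, we can choose $g$ with
$0\le g''\in C_c^\infty(\R)$ such that both $g(\sum y_i)$ and
$g(\sum y_i)+\Psi(y)$ are directionally convex. Hence a countable subfamily of
$\D_1$ determines the law of a random continuous function with bounded moments.

For two such random functions, let $d(u,u')$ be the infimum of $\E\|u-u'\|_J$
over all couplings. If $\sigma$ is regular, Lemma \ref{kato} shows that any two
$\sigma$-solutions satisfy
\begin{equation}\label{contr}
d(v_t,v_t')\le e^{t/2}d(v_0,v_0').
\end{equation}

\begin{prop}\label{err}
Let $\sigma$ be regular. Let $u$ be an It\^o field with noise coefficient
$\beta$ and drift $f$, and let $v$ be the $\sigma$-solution with $v_0=u_0$. Let
$\tau$ be a stopping time, and let $F\in\D_1$ depend only on the restriction to
$[-R,R]$. If $|\beta|\le\sigma(y,u)$ on $[0,\tau]\times(-2R,2R)$, then
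\[
\E F(u_T)-\E F(v_T)\le C\Big\{\P(\tau<T)^{1/2}+\frac1R
+\int_0^T\int_{-2R}^{2R}\E|f_s(y)|\,dy\,ds\Big\}.
\]
If instead $|\beta|\ge\sigma(y,u)$ on that set, the same bound holds for
$\E F(v_T)-\E F(u_T)$. The constant depends only on $F$, $T$, $K$ and a bound
for the second moments of $u$ and $\beta$ on $[0,T]\times\R$.
\end{prop}

\begin{proof}
Put $\eta=|\beta|-\sigma(y,u)$ on $[0,\tau]\times(-2R,2R)$, and $\eta=0$
elsewhere. Let $\hat u$ be given by (F1) with $\hat u_0=u_0$ and
\[
\varsigma(s,y,r)={\rm sgn}(\beta_s(y))\,\big(\sigma(y,r)+\eta_s(y)\big)^+,
\qquad{\rm sgn}(0)=1 .
\]
In the first case $|\varsigma|\le\sigma$ everywhere, so Lemma \ref{dcx} gives
$\E F(\hat u_T)\le\E F(v_T)$. In the second case both inequalities are reversed.
Since $|\varsigma|\le K(1+|r|)+|\beta|$, Gronwall's lemma bounds the second
moments of $\hat u$ by a constant of the stated kind.

On $[0,\tau]\times(-2R,2R)$ we have $\beta=\varsigma(s,y,u_s(y))$. So Lemma
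\ref{kato} applies to $u$ and $\hat u$ with $\varphi=\chi_R$. As
$\int|\chi_R''|=C/R$, it gives
\[
\E\big[\<|u_T-\hat u_T|,\chi_R\>;T\le\tau\big]
\le\frac CR+\int_0^T\int_{-2R}^{2R}\E|f_s(y)|\,dy\,ds .
\]
This bounds $\E|F(u_T)-F(\hat u_T)|$ on $\{T\le\tau\}$. On $\{\tau<T\}$ use the
Cauchy--Schwarz inequality.
\end{proof}

Put $a_A(x,r)=a(\pi_Ax,\pi_Ar)$. Conditions \ref{c1} and \ref{c2} pass from $a$
to $a_A$. We call a coefficient \emph{reduced} if it satisfies Condition
\ref{c1} with factors such that $G(x,r)=G(\pi_Ax,\pi_Ar)$ and $q=q\circ\pi_A$ for
some $A$. A reduced coefficient is bounded, and all the bounds on $G$ in the two
conditions are then global.

\begin{prop}\label{shift}
Let $a$ be reduced. Let $u$ and $\tilde u$ be It\^o fields with
\[
\beta^2\le a^*(y,u),\qquad\tilde\beta^2\ge\kappa\,a_*(y,\tilde u).
\]
Assume either that $\kappa>1$, or that $\kappa=1$ and Condition \ref{c2}(b)
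holds. Then, for $F\in\D_1$ and $T>0$,
\[
\E F(u_T)\le\E F(\tilde u_T)+C_{F,T}\,d(u_0,\tilde u_0),
\]
where $C_{F,T}$ is $e^{T/2}$ times the Lipschitz constant of $F$ for
$\|\cdot\|_J$.
\end{prop}

\begin{proof}
If $\kappa>1$, put $\eps=\sqrt\kappa-1$ and $b=0$. If $\kappa=1$, put $\eps=0$
and $b=2L$, where $L$ is a Lipschitz constant of $\log G$ in $r$. In both cases,
for all small $c>0$,
\begin{equation}\label{Gb}
(1+\eps)G(x,r')\le\kappa(1+bc)^2G(x,r)\qquad\text{whenever }|r'-r|\le2c .
\end{equation}

\emph{Step 1. The direction of the shift.} Let $U_+$ (respectively $U_-$) be the
open set of points near which $q$ is $\eps$-increasing (respectively
$\eps$-decreasing). Their complements are compact and disjoint. Choose a
continuous $\vartheta:\R\to[-1,1]$ which equals $1$ near $\R\setminus U_-$ and
$-1$ near $\R\setminus U_+$. By compactness there is $\delta>0$ such that, on
$[r-\delta,r+\delta]$, the function $q$ is $\eps$-increasing if
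$\vartheta(r)>-1$ and $\eps$-decreasing if $\vartheta(r)<1$.

Let $c\le\delta/2$, $|z-\vartheta(r)|\le1/4$ and $|r'-(r-cz)|\le c/4$. Then
$|r'-r|\le3c/2$, and we claim that
\[
q(r')\le(1+\eps)q_*(r).
\]
If $\vartheta(r)=1$, then $r'\le r-c/2$ and $q$ is $\eps$-increasing on
$[r-\delta,r+\delta]$, which gives the claim. The case $\vartheta(r)=-1$ is
symmetric. If $|\vartheta(r)|<1$, then $q$ is both $\eps$-increasing and
$\eps$-decreasing there, and the claim again follows.

For small $c$, choose $n\ge K\vee(4\|a\|_\infty^{1/2}/c)$ and put
$\sigma=\sigma_n^+$. By \eqref{near}, \eqref{Gb} and the claim,
\begin{equation}\label{key}
\sigma(x,r-cz)^2\le\kappa(1+bc)^2a_*(x,r)
\qquad\text{whenever }|z-\vartheta(r)|\le\tfrac14 .
\end{equation}

\emph{Step 2. The adapted shift.} Put $g=\vartheta(\tilde u)+b\tilde u$ and, for
$N\ge1$,
\[
\xi_t=e^{-Nt}P_tg_0+\int_0^tNe^{-N(t-s)}P_{t-s}g_s\,ds .
\]
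Then $\xi$ is an It\^o field with zero noise coefficient and drift $N(g-\xi)$.
It is an average of values of $g$, so its moments are bounded uniformly in $N$.
Almost surely, $g$ is continuous and $\|g_0\|_J+\int_0^T\|g_s\|_Jds<\infty$. The
averaging kernel is an approximate identity with Gaussian tails, so $\xi\to g$
locally uniformly as $N\to\infty$. Hence, for fixed $R$, the stopping times
\[
\tau_N=\inf\Big\{t:\sup_{|x|\le2R}|\xi_t(x)-g_t(x)|\ge\tfrac14\Big\}
\]
tend to infinity almost surely. Define
\[
w=(1+bc)\tilde u-c\xi=\tilde u-cz,\qquad z=\xi-b\tilde u .
\]
This is an It\^o field with noise coefficient $(1+bc)\tilde\beta$ and drift
$-cN(g-\xi)$. On $[0,\tau_N]\times(-2R,2R)$ we have
$|z-\vartheta(\tilde u)|\le1/4$. So \eqref{key} gives
$(1+bc)|\tilde\beta|\ge\sigma(y,w)$ on that set.

\emph{Step 3. Comparison.} Let $v$ and $v'$ be the $\sigma$-solutions started at
$u_0$ and $w_0$. Since $|\beta|\le\sigma(y,u)$, Lemma \ref{dcx},
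\eqref{contr} and Proposition \ref{err} give, for large $R$,
\begin{align*}
\E F(u_T)&\le\E F(v_T)\le\E F(v_T')+C_{F,T}\,d(u_0,w_0)\\
&\le\E F(w_T)+C_{F,T}\,d(u_0,w_0)+C\big\{\P(\tau_N<T)^{1/2}+R^{-1}+cNR\big\}.
\end{align*}
The constant $C$ does not depend on $c$, $n$, $N$ or $R$. Moreover
$\E|w_t(x)-\tilde u_t(x)|\le Cc$ for $t\le T$. Let $c\to0$, then $N\to\infty$,
and finally $R\to\infty$.
\end{proof}

\begin{prop}\label{dil}
Let $a$ be reduced, and suppose that for some $x_*\in\R$,
\begin{equation}\label{star}
G(x_*+\lambda y,r)\ge\lambda^{-1/2}G(x_*+y,r),\qquad\lambda\ge1,\ y,r\in\R .
\end{equation}
Then two relaxed solutions with the same initial law have the same law at each
time.
\end{prop}

\begin{proof}
Call the solutions $u$ and $\tilde u$, and take $x_*=0$. For $\lambda>1$, the
field $\tilde u^\lambda_t(x)=\tilde u_{\lambda^2t}(\lambda x)$ is an It\^o field
for the rescaled filtration and white noise. Its noise coefficient is
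$\lambda^{1/2}\tilde\beta_{\lambda^2t}(\lambda x)$, whose square is at least
$\lambda^{1/2}a_*(x,\tilde u^\lambda)$ by \eqref{star}. Proposition \ref{shift}
gives
\[
\E F(u_T)\le\E F(\tilde u^\lambda_T)+C_{F,T}\E\|\tilde u_0-\tilde u_0^\lambda\|_J,
\qquad F\in\D_1 .
\]
Let $\lambda\downarrow1$, using continuity and the moment bounds. Then exchange
$u$ and $\tilde u$.
\end{proof}

Let $v^{n,\pm}$ be the $\sigma_n^\pm$-solutions with a common initial field. We
say that a reduced coefficient has \emph{no gap} if, for every initial field,
\begin{equation}\label{gap}
\lim_{n\to\infty}\big[\E F(v_T^{n,+})-\E F(v_T^{n,-})\big]=0,
\qquad T>0,\ F\in\D_1 .
\end{equation}
By Lemma \ref{tight}, \eqref{gap} holds for a given initial law as soon as all
relaxed solutions with that initial law have the same law at each time. The next
proof adapts the localization scheme of \cite{LXYa}.

\begin{prop}\label{loc}
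A reduced coefficient satisfying Condition \ref{c2}(a) has no gap.
\end{prop}

\begin{proof}
Let $h=T/k\le1$ with $k$ an integer. For $0\le j<k$, let $y^{n,\pm}$ be the
$\sigma_n^\pm$-solutions started at $v^{n,+}_{jh}$. We shall prove that
\begin{equation}\label{one}
\limsup_{n\to\infty}d(y_h^{n,+},y_h^{n,-})\le Ch^2,
\end{equation}
with $C$ independent of $j$ and $k$. This suffices. Indeed, replace $\sigma_n^-$
by $\sigma_n^+$ on one time interval $[jh,(j+1)h]$ after another. By
\eqref{contr} and the triangle inequality,
$\limsup_nd(v_T^{n,+},v_T^{n,-})\le Ckh^2=CTh$, and we let $k\to\infty$.

The initial fields $v^{n,+}_{jh}$ are tight in $n$, and their moments are bounded
uniformly in $n,j,k$. The constants below are uniform in these indices and in the
cell indices $l,l'$.

\emph{Step 1. Second moments.} Let $L$ be a Lipschitz constant of $\log G$ in $x$
on the components of $\R\setminus S$. Choose $\ell\in(0,1]$ such that
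$5\ell L\le1/2$ and each closed interval of length $5\ell$ contains at most one
point of $S$. Put $\phi_l=1_{[l\ell,(l+1)\ell)}$ and
\[
\Gamma_n(l,l')=\E\big[\<y_h^{n,+},\phi_l\>\<y_h^{n,+},\phi_{l'}\>\big]
-\E\big[\<y_h^{n,-},\phi_l\>\<y_h^{n,-},\phi_{l'}\>\big].
\]
We claim that, for every $N$,
\begin{equation}\label{cov}
\limsup_{n\to\infty}|\Gamma_n(l,l')|\le C_Nh^N .
\end{equation}
The contributions of the initial field cancel. So, if $|l-l'|\ge2$, the It\^o
isometry gives
\[
|\Gamma_n(l,l')|\le\|a\|_\infty\int_0^h\<P_s\phi_l,P_s\phi_{l'}\>ds
\le Ce^{-\ell^2/(4h)} .
\]

Suppose that $|l-l'|\le1$. Put $I=[(l-2)\ell,(l+3)\ell]$ and
$a^I(x,r)=a(\pi_Ix,r)$. Let $x_*$ be the point of $S\cap I$, or the midpoint of
$I$ if there is none. The function $\log G(\pi_I\,\cdot,r)$ is $L$-Lipschitz on
each side of $x_*$, and it is constant on each side beyond distance $5\ell$.
Hence it changes by at most $5\ell L\log\lambda$ between $x_*+y$ and
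$x_*+\lambda y$. Thus $a^I$ satisfies \eqref{star}.

Define $z^{n,\pm}$ like $y^{n,\pm}$, with the same initial field and noise, but
using $a^I$ in place of $a$. Apply Lemma \ref{tight} along subsequences and use
Proposition \ref{dil}. It follows that the analogue of $\Gamma_n(l,l')$ for
$z^{n,\pm}$ tends to zero.

On $I$, the equations for $y^{n,\pm}$ and $z^{n,\pm}$ have the same coefficients.
Choose nonnegative smooth $\varphi_0,\dots,\varphi_{2N}$, compactly supported in
the interior of $I$, with $\varphi_0\ge\phi_l\vee\phi_{l'}$ and
$|\varphi_i''|\le\varphi_{i+1}$. By Lemma \ref{kato},
$m=\E|y^{n,\pm}-z^{n,\pm}|$ satisfies
$\<m_t,\varphi_i\>\le\int_0^t\<m_s,\varphi_{i+1}\>ds$. Iterating gives
$\<m_h,\varphi_0\>\le C_Nh^{2N}$. By the Cauchy--Schwarz inequality and the moment
bounds, replacing $z^{n,\pm}$ by $y^{n,\pm}$ changes $\Gamma_n(l,l')$ by at most
$C_Nh^N$. This proves \eqref{cov}.

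\emph{Step 2. From second moments to $d$.} Let $M=\lceil1/h\rceil$, and divide
$[-M\ell,M\ell)$ into $p=2M^5$ equal intervals. Let $Y^\pm\in\R^p$ be the vector
of integrals of $y_h^{n,\pm}$ over these intervals. By (F2),
\[
\E|y_h^{n,\pm}(x)-y_h^{n,\pm}(x')|\le C\big(h^{-1/2}|x-x'|+|x-x'|^{1/2}\big).
\]
Replace $y_h^{n,\pm}$ by its average on each interval, and by zero outside
$[-M\ell,M\ell)$. This costs at most $Ch^2$ in $d$. By Kantorovich--Rubinstein
duality,
\[
d(y_h^{n,+},y_h^{n,-})\le Ch^2+\sup_\Psi\big[\E\Psi(Y^+)-\E\Psi(Y^-)\big],
\]
where $\Psi$ ranges over the $1$-Lipschitz functions for the $\ell^1$ norm.
Convolve $\Psi$ with a product mollifier supported in $[-\theta,\theta]^p$, where
$\theta=h^2/p$. The result $\Psi_\theta$ satisfies $|\Psi-\Psi_\theta|\le h^2$ and
$|\partial_i\partial_{i'}\Psi_\theta|\le C_0/\theta$, with $C_0$ absolute. So
$C_0\theta^{-1}(\sum y_i)^2-\Psi_\theta(y)$ is directionally convex. Since
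$\sigma_n^-\le\sigma_n^+$, Lemma \ref{dcx} gives
\[
\E\Psi_\theta(Y^+)-\E\Psi_\theta(Y^-)
\le\frac{C_0}\theta\sum_{l,l'=-M}^{M-1}\Gamma_n(l,l') .
\]
The right side does not depend on $\Psi$, and its upper limit is at most
$C_Nh^{N-9}$ by \eqref{cov}. Taking $N=11$ proves \eqref{one}.
\end{proof}

\begin{lemma}\label{final}
Suppose that $a$ satisfies Condition \ref{c1}, and that $a_A$ has no gap for
every integer $A\ge1$. Then two relaxed solutions with the same initial law have
the same law.
\end{lemma}

\begin{proof}
Let $u$ be a relaxed solution and $F\in\D_1$. Take $R$ large and $A\ge2R$, and let
$\tau_A$ be the first time that $\sup_{|x|\le2R}|u_t(x)|\ge A$. Let $\sigma_n^\pm$
and $v^{n,\pm}$ be defined from $a_A$, with initial field $u_0$. On
$[0,\tau_A)\times(-2R,2R)$ we have $\sigma_n^-(y,u)\le|\beta|\le\sigma_n^+(y,u)$.
Proposition \ref{err} gives
\[
\E F(v_T^{n,-})-\rho\le\E F(u_T)\le\E F(v_T^{n,+})+\rho,
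\qquad\rho=C\big\{\P(\tau_A<T)^{1/2}+R^{-1}\big\},
\]
with $C$ independent of $n$, $A$ and $R$. A second relaxed solution $\tilde u$
with the same initial law satisfies the corresponding bounds. Let $n\to\infty$
using \eqref{gap}, then $A\to\infty$, and then $R\to\infty$. We obtain
$\E F(u_T)=\E F(\tilde u_T)$. So $u_T$ and $\tilde u_T$ have the same law.

Suppose inductively that $(u_{t_1},\dots,u_{t_k})$ and
$(\tilde u_{t_1},\dots,\tilde u_{t_k})$ have the same law, where
$t_1<\dots<t_k$. Reweight the two probability measures by the same bounded
positive function of these vectors, normalized to have mean one. Under the new
measures, $u_{t_k+\cdot}$ and $\tilde u_{t_k+\cdot}$ are relaxed solutions with a
common initial law. The first part of the proof extends the equality in law to
any further time $t_{k+1}>t_k$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
Under Condition \ref{c2}(a), each $a_A$ has no gap by Proposition \ref{loc}.
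Under (b), apply Proposition \ref{shift} with $\kappa=1$, in both orders, to two
relaxed solutions for $a_A$ with the same initial law. They have the same law at
each time, so again $a_A$ has no gap. Lemmas \ref{reg} and \ref{final} give
uniqueness for \eqref{spde}. Theorem \ref{t1} then gives the assertion on the MP.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{t3}.}
Fix $A$, $F\in\D_1$, $T>0$ and $\psi\in C_c(\R)$. Let $V_-(\kappa)$ and
$V_+(\kappa)$ be the infimum and supremum of $\E F(u_T)$ over the relaxed
solutions for $\kappa a_A$ started at $\psi$. By Proposition \ref{shift},
$V_+(\kappa)\le V_-(\kappa')$ whenever $\kappa<\kappa'$. The open intervals
$(V_-(\kappa),V_+(\kappa))$ are therefore disjoint, and only countably many of
them are nonempty.

Let $\mathcal N$ be the union of these exceptional sets of $\kappa$ over integer
$A$, rational $T$, a countable determining family of $F$, and a countable
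$\|\cdot\|_J$-dense set of $\psi$. Let $\kappa\notin\mathcal N$. The relaxed
solutions for $\kappa a_A$ started at one of these $\psi$ have the same law at
rational times, and hence at all times. So \eqref{gap} holds for these initial
values and for their finite mixtures. Such mixtures are dense for $d$, and
\eqref{contr} extends \eqref{gap} to every initial field. Thus $\kappa a_A$ has no
gap for any $A$, and we conclude as in the proof of Theorem \ref{main}. \qed

\section{Appendix}

For $n\ge2$, let $C_i=[i/n,(i+1)/n)$ with $-n^2\le i<n^2$. Regard the indices as
a cycle, and let $Q$ be the generator of the walk which jumps to each neighbour
at rate $n^2/2$. Let $u$ be an It\^o field with noise coefficient $\beta$ and
drift $f$. Given predictable coefficients $\varsigma_n(s,y,r)$, consider the
finite system
\begin{equation}\label{lat}
dU_i=\Big(\sum_jQ_{ij}U_j+n\int_{C_i}f_s(y)dy\Big)ds
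+n\int_{C_i}\varsigma_n(s,y,U_i)W(ds,dy),
\end{equation}
with $U_i(0)=n\int_{C_i}u_0$. Put $U^n_t(x)=U_i(t)$ for $x\in C_i$, and
$U_t^n(x)=0$ outside $[-n,n)$. For deterministic coefficients, approximations of
this type are studied in \cite{JKM}.

\begin{lemma}\label{conv}
Suppose that the $\varsigma_n$ are $L$-Lipschitz in $r$, that the moments of
$\varsigma_n(s,y,0)$ are bounded on strips uniformly in $n$, and that
$\varsigma_n(s,y,u_s(y))\to\beta_s(y)$ almost everywhere. Then
$e_n(t,x)=\E|U_t^n(x)-u_t(x)|^2$ is bounded on $(0,T]\times\R$ uniformly in $n$,
and it tends to zero pointwise.
\end{lemma}

\begin{proof}
The field $U^n$ satisfies \eqref{mild} with $\beta$ replaced by
$\varsigma_n(s,y,U^n_s(y))$, and with $p_t(x-y)$ replaced by the kernel
\[
k_t^n(x,y)=n(e^{tQ})_{ij}
=\frac1{2n}\sum_{m=-n^2}^{n^2-1}e^{-tn^2(1-\cos(\pi m/n^2))}
\cos\frac{\pi m(i-j)}{n^2}
\]
for $x\in C_i$, $y\in C_j$. The kernel is zero outside $[-n,n)^2$. The sum is a
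Riemann sum for the Fourier integral of $p_t$, and $1-\cos z\ge2z^2/\pi^2$ on
$[-\pi,\pi]$. Hence $k^n_t\le C(1+t^{-1/2})$ and $k_t^n(x,y)\to p_t(x-y)$. Since
$\int k_t^n(x,y)dy\le1$, Scheff\'e's lemma gives convergence in $L^1(dy)$. It
follows that $k^n_\cdot(x,\cdot)\to p_\cdot(x-\cdot)$ in $L^2([0,T]\times\R)$.

The bound $\int k^n_t(x,y)^2dy\le C(1+t^{-1/2})$ and Gronwall's lemma show that
$e_n$ is uniformly bounded. Now write
\[
k^n\varsigma_n(U^n)-p\beta
=k^n[\varsigma_n(U^n)-\varsigma_n(u)]+k^n[\varsigma_n(u)-\beta]+(k^n-p)\beta .
\]
For each $(t,x)$ this gives
\[
e_n(t,x)\le o(1)+CL^2\int_0^t\int_\R k^n_{t-s}(x,y)^2e_n(s,y)\,dy\,ds .
\]
By Fatou's lemma, the bounded function $e=\limsup_ne_n$ satisfies
$\sup_xe(t,x)\le C\int_0^t(t-s)^{-1/2}\sup_ye(s,y)\,ds$. Hence $e=0$.
\end{proof}

\begin{lemma}\label{kato}
Let $u$ and $v$ be It\^o fields driven by the same noise, with noise coefficients
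$\beta,\beta'$ and drifts $f,0$. Let $I$ be an open interval and $\tau$ a stopping
time. Suppose that $|\beta-\beta'|\le L|u-v|$ on $[0,\tau]\times I$ for some
constant $L$. Then $m_t(x)=\E[|u_t(x)-v_t(x)|;t\le\tau]$ satisfies
\[
\<m_t,\varphi\>\le\<m_0,\varphi\>
+\int_0^t\Big(\frac12\<m_s,\varphi''\>+\E\<|f_s|,\varphi\>\Big)ds
\]
for every nonnegative $\varphi\in C_c^\infty(I)$. If $I=\R$, we may also take
$\varphi=J$.
\end{lemma}

\begin{proof}
The noise coefficient of $u-v$ can be written as $\theta(u-v)+\eta$, where
$\theta,\eta$ are predictable, $|\theta|\le L$, and $\eta=0$ on $[0,\tau]\times I$.
Let $U$ solve \eqref{lat} for the field $u-v$, with $\varsigma_n=\theta r+\eta$.
If $C_i\subset I$, then $d\<U_i\>\le nL^2U_i^2ds$ up to time $\tau$. Apply It\^o's
formula to $(U_i^2+\delta)^{1/2}$ and let $\delta\to0$. The second order term is
$O(\delta^{1/2})$, and the off-diagonal entries of $Q$ are nonnegative. We obtain
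\[
\E|U_i(t\wedge\tau)|\le\E|U_i(0)|
+\E\int_0^{t\wedge\tau}\Big(\sum_jQ_{ij}|U_j(s)|+n\int_{C_i}|f_s|\Big)ds .
\]
The left side is at least $\E[|U_i(t)|;t\le\tau]$. Multiply by $\varphi(i/n)/n$,
sum over $i$, and use the symmetry of $Q$ to move it onto $\varphi$. Lemma
\ref{conv} allows us to let $n\to\infty$. For the last assertion, take
$\varphi=J\chi_R$ and let $R\to\infty$.
\end{proof}

The positivity of second derivatives in the next proof is the observation of
\cite{CFG}. Lemma \ref{conv} lets us apply it to an arbitrary adapted noise
coefficient, without any derivative estimate that is uniform in the mesh.

\begin{lemma}\label{dcx}
Let $\sigma$ be regular, let $u$ be an It\^o field, and let $v$ be the
$\sigma$-solution with $v_0=u_0$. If $|\beta|\le\sigma(y,u)$, then
$\E F(u_T)\le\E F(v_T)$ for all $F\in\D$. If $|\beta|\ge\sigma(y,u)$, the reverse
inequality holds.
\end{lemma}

\begin{proof}
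Let $\sigma_n$ be $1/n$ plus the mollification in $r$ of $\sigma\wedge n$ at scale
$1/n$. Put $\eta=|\beta|-\sigma(y,u)$ and
$\varsigma_n={\rm sgn}(\beta)(\sigma_n+\eta)^+$, with ${\rm sgn}(0)=1$. Then
$|\varsigma_n|\le\sigma_n$ in the first case, and $|\varsigma_n|\ge\sigma_n$ in the
second. Let $U$ and $V$ solve \eqref{lat} with $f=0$ and with coefficients
$\varsigma_n$ and $\sigma_n$, respectively. By Lemma \ref{conv},
$\E F(U_T^n)\to\E F(u_T)$ and $\E F(V^n_T)\to\E F(v_T)$. So it suffices to compare
$U$ and $V$ for fixed $n$.

The diffusion $V$ has generator
\[
\mathcal L=\sum_{i,j}Q_{ij}z_j\partial_i+\frac12\sum_ib_i(z_i)\partial_i^2,
\qquad b_i(r)=n^2\int_{C_i}\sigma_n(y,r)^2dy .
\]
Each $b_i$ is smooth, bounded, and bounded away from zero, with bounded
derivatives. Hence $H(t,z)=\E_zF(V^n_t)$ is smooth, its derivatives grow at most
polynomially, and $\partial_tH=\mathcal LH$. Differentiating twice, we find that
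$H_{ij}=\partial_i\partial_jH$ satisfies
\begin{align*}
\partial_tH_{ij}={}&\mathcal LH_{ij}+\tfrac12b_i'(z_i)\partial_iH_{ij}
+\tfrac12b_j'(z_j)\partial_jH_{ij}+\sum_kQ_{ik}H_{kj}+\sum_kQ_{jk}H_{ik}\\
&+\tfrac12 1_{\{i=j\}}b_i''(z_i)H_{ij}.
\end{align*}
The first line is the generator of a Markov process in $(z,i,j)$: the two indices
are independent $Q$-chains, and $z$ has an additional bounded drift. The second
line is a bounded potential. Since $F\in\D$, we have $H_{ij}(0,\cdot)\ge0$. The
Feynman--Kac formula therefore gives $H_{ij}\ge0$ at all times.

Finally, It\^o's formula for $H(T-s,U(s))$ yields
\begin{multline*}
\E F(U^n_T)-\E F(V^n_T)\\
=\frac{n^2}2\sum_i\E\int_0^TH_{ii}(T-s,U(s))
\int_{C_i}\big[\varsigma_n(s,y,U_i(s))^2-\sigma_n(y,U_i(s))^2\big]dy\,ds .
\end{multline*}
The right side is nonpositive in the first case and nonnegative in the second.
\end{proof}

\end{document}
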